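# A Cremer Julia set computable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a quadratic polynomial with a Cremer fixed point whose Julia set is computable in polynomial time. This answers a question of A. Dudko and Yampolsky. More generally, one algorithm computes the filled Julia set of $e^{2\pi i\theta}z+z^2$ in polynomial time for every $\theta$ of high type, given truncations of the partial quotients of $\theta$. We also obtain a polynomial-time filled Julia set whose boundary is not computable.

## 1. Introduction

Let $P_\theta(z)=e^{2\pi i\theta}z+z^2$, with filled Julia set $K_\theta$ and Julia set $J_\theta=\partial K_\theta$. For irrational $\theta$, the origin is a *Cremer point* if $P_\theta$ is not linearizable there. In that case $J_\theta=K_\theta$.

A compact set $Z\subset\mathbb C$ is *computable in polynomial time* if there is an algorithm with the following property. Given $n$ and a dyadic point $z$ with $O(n)$ bits, it runs in time polynomial in $n$, outputs 1 if $\operatorname{dist}(z,Z)\le2^{-n}$, and outputs 0 if $\operatorname{dist}(z,Z)\ge 2^{1-n}$.

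### Previous results

- Polynomial-time algorithms are known for hyperbolic Julia sets (Braverman [Br1], Rettinger [Re]), parabolic ones (Braverman [Br2]), and maps with non-recurrent critical orbits (Dudko [Du]). They are also known for the Feigenbaum map and almost every real quadratic map (Dudko–Yampolsky [DY1, DY2]). None of these maps has a Cremer point.
- Cremer quadratic Julia sets are computable (Binder–Braverman–Yampolsky [BBY2]), as are all filled Julia sets (Braverman–Yampolsky [BY2]). These results give no time bound.
- Siegel Julia sets can be non-computable, even for computable $\theta$ [BY1]. Both Siegel [BBY1] and Cremer [DY3] Julia sets can have arbitrarily high complexity.

Dudko and Yampolsky [DY3, Question (I)] ask whether at least one Cremer Julia set can be computed with a practical, for instance polynomial, running time. We answer the polynomial-time question.

### New results

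Write $\theta=[a_0,a_1,\dots]=1/(a_0+1/(a_1+\cdots))$ and $\alpha_k=[a_k,a_{k+1},\dots]$. Put $q_{-1}=0$, $q_0=1$ and $q_{k+1}=a_kq_k+q_{k-1}$. Let $\mathrm{HT}_N$ be the set of irrationals with all $a_k\ge N$. A *digit oracle* returns $\min(a_k,2^p)$ at cost $k+p$.

**Theorem A.** There are an integer $N$, an algorithm and a polynomial such that, for every $\theta\in \mathrm{HT}_N$, the algorithm computes $K_\theta$ from a digit oracle in time bounded by that polynomial.

**Theorem B.** Let $N$ be large and define $\theta$ by $a_k=N\cdot2^{q_k}$. Then $P_\theta$ has a Cremer point, and $J_\theta$ is computable in polynomial time without an oracle.

**Theorem C.** There is a polynomial-time computable $\theta$ such that $K_\theta$ is computable in polynomial time, but $\partial K_\theta$ is not computable.

The lower bounds in [DY3] concern an oracle for the real number $\theta$. That oracle cannot quickly reveal the digits following a huge one, so there is no conflict with Theorem A. Our $N$ is not explicit, and the algorithm contains finitely many constants obtained by compactness. We do not claim that it is fast in practice.

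### Method

The key idea of Braverman and Yampolsky [BY1] is to insert huge partial quotients far out in the expansion of $\theta$. Each one changes the Brjuno sum, and hence the size of the Siegel disk, by a prescribed amount. Yet an algorithm approximating $\theta$ to moderate precision never has to write it down.

We use the same insertions to prove Theorem C. Theorem A shows that an algorithm drawing $K_\theta$ need not write them down either. To prove it, we follow orbits through the Inou–Shishikura renormalization tower. The use of long iterates near a parabolic point comes from [Br2]. Speeding up orbits by renormalization comes from [DY1], and measuring progress in the hyperbolic metric outside the postcritical set comes from [Mc, DY1].

## 2. Theorem A implies Theorems B and C

Let $B(\theta)=\sum_{k\ge0}\alpha_0\cdots\alpha_{k-1}\log(1/\alpha_k)$. By Brjuno and Yoccoz [Y], the origin is a Cremer point exactly when $B(\theta)=\infty$.

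Let $\delta_k\in\{0,1,2^{-1},\dots,2^{-k}\}$ be computable in time polynomial in $k$, and put
$$a_k=N\cdot 2^{\lceil\delta_kq_k\rceil}.$$
Since $1/(2q_k)\le\alpha_0\cdots\alpha_{k-1}\le1/q_k$, the $k$-th term of $B(\theta)$ lies between $\frac12\delta_k\log2$ and $\delta_k\log 2+O(1/q_k)$.

The digit oracle can be simulated in polynomial time. To find $\min(a_k,2^p)$, run the recursion with all numbers capped at $2^b$, where $b=2(k+p)+4$. This is correct because, for $j\le k$, the conditions $q_j\ge2^b$ and $\delta_j\ne0$ imply $a_j\ge2^b$. So $\theta$ and $K_\theta$ are computable in polynomial time. Taking all $\delta_k=1$ proves Theorem B.

For Theorem C, use the Cantor pairing $\langle e,t\rangle$. Put $\delta_{\langle e,t\rangle}=2^{-e}$ if Turing machine $e$ halts at exactly step $t$, and $0$ otherwise. Then $B(\theta)<\infty$. The number $B(\theta)$ is not computable: otherwise we could bound the tails of its series effectively and decide halting.

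Let $r(\theta)$ be the conformal radius of the Siegel disk. If $J_\theta$ were computable, then $r(\theta)$ would be computable, by a theorem of Binder, Braverman and Yampolsky (see [BY1, §2]). We show that this would make $B(\theta)$ computable.

Let $\gamma_t=[a_0,\dots,a_t,N,N,\dots]$. The numbers $B(\gamma_t)$ are uniformly computable. So are the coefficients $b_j$ of the linearizing series $z+\sum b_jz^j$ of $P_{\gamma_t}$. This series is univalent on its disk of convergence, whose radius is $r(\gamma_t)$. Littlewood's coefficient bound therefore gives
$$r(\gamma_t)=\inf_{j\ge2}(3j/|b_j|)^{1/(j-1)}.$$
Thus $r(\gamma_t)$ is uniformly computable from above.

Cheraghi and Chéritat [CC] proved that $\Upsilon=B+\log r$ is $\frac12$-Hölder on $\mathrm{HT}_N$ for large $N$. Hence
$$\Upsilon(\theta)=\inf_t\big(\Upsilon(\gamma_t)+C|\theta-\gamma_t|^{1/2}\big)$$
is computable from above. If $r(\theta)$ were computable, $B(\theta)$ would be computable from above. Its series computes it from below, which gives the contradiction. ∎

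## 3. Results used from renormalization theory

From now on $c,C>0$ denote constants independent of $\theta$, $k$ and $n$. We choose parameters in the order $R,Y,T,A,\kappa$, and choose $N$ last.

Put
$$S(z)=z(1+z)^2,\quad v=-\tfrac4{27},\quad \Psi(x)=\frac{-4x}{(1+x)^2},\quad \operatorname{Exp}\xi=v\,\overline{e^{2\pi i\xi}}.$$
Let $V=\Psi(\hat{\mathbb C}\setminus E)$, where $E$ is the filled ellipse with center $-0.18$, horizontal semiaxis $1.24$ and vertical semiaxis $1.04$.

Let $g_0(z)=z+\frac{27}{16}z^2$, and let $z_*=-\frac{16}{27}$ be its nonzero root. We work with $f_0(z)=g_0(e^{2\pi i\theta}z)$, which is linearly conjugate to $P_\theta$.

Facts (R1)–(R4) are from Inou and Shishikura [IS, Main Theorems 1–3, §§2–3 and §5.A]. See also [BC, CC, Ch1, SY], which include the uniform constants in (R2). They hold for $\theta\in\mathrm{HT}_N$ with $N$ large.

**(R1) The maps.** There is a Jordan domain $V'\Supset V$ with $-1\notin\overline{V'}$ such that the successive renormalizations of $f_0$ have the form $f_k=S\circ\varphi_k^{-1}$ for $k\ge1$. Here $\varphi_k$ is univalent on $V'$, $\varphi_k(0)=0$, and $f_k'(0)=e^{2\pi i\alpha_k}$. Each $f_k$ has a single critical point. It is simple and has image $v$.

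**(R2) Fatou coordinates.** There is a conformal map $\Phi_k$ from a petal of $f_k$ onto a strip $\{0<\operatorname{Re}\xi<1/\alpha_k-O(1)\}$, with $\Phi_k\circ f_k=\Phi_k+1$ and $\Phi_k(v)=1$. For $k\ge1$ the petal lies in $\varphi_k(V)$. A branch of $\arg z$ has uniformly bounded oscillation on the petal. When the maps converge to a parabolic map, $\Phi_k$ and $\Phi_k-1/\alpha_k$ converge to its attracting and repelling Fatou coordinates.

For a large integer $R$, define the *gate* and its projection by
$$G_k=\Phi_k^{-1}\{R\le\operatorname{Re}\xi\le1/\alpha_k-R\},\qquad \Pi_k=\operatorname{Exp}\circ\,\Phi_k:G_k\to\mathbb C^*.$$

**(R3) Return maps.** There is $\ell=\ell(R)$ with the following property. Let $z\in G_k$ with $\Pi_kz\in\varphi_{k+1}(V')$. After leaving $G_k$, the orbit of $z$ returns within $\ell$ steps, at a point $z'$ satisfying
$$\operatorname{Re}\Phi_k(z')<R+1,\qquad \Pi_kz'=f_{k+1}(\Pi_kz).$$
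The intermediate points lie in $\varphi_k(V)$ if $k\ge1$. If $k=0$, they avoid a fixed disk about $z_*$.

This is the original form of the construction in [IS, §5.A], where the horn map on the whole larger domain is obtained by iterating inside the smaller one. We have shrunk their $V'$ slightly, so that compactness gives a uniform $\ell$. For $g_0$ the orbits in question lie in the parabolic basin, which does not contain $z_*$.

**(R4) Parabolic limits.** Renormalization extends continuously to $\alpha=0$, where it is a uniform contraction in the Teichmüller metric. Let $g_k=S\circ\psi_k^{-1}$ be the successive renormalizations of $g_0$. Each $g_k$ extends to a map which, away from $0$, is a branched covering of $\mathbb C^*$ whose critical points are all simple and all map to $v$ (see also [Sh1, §5]).

The image of renormalization is bounded in the Teichmüller metric, because $V\Subset V'$. So $j$ parabolic renormalizations send the whole class into a small neighborhood of a fixed point $g_\infty$ when $j$ is large. For fixed $j$ and large $N$, continuity gives the same for $j$ near-parabolic renormalizations. Consequently $g_k\to g_\infty$, and $\varphi_k-\psi_k\to0$ on compact subsets of $V'$ as $N\to\infty$, uniformly in $k$ and $\theta$.

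We may therefore fix rational polygonal Jordan domains with
$$\varphi_k(V)\Subset U_k^-\Subset U_k\Subset U_k^+\Subset\varphi_k(V')\qquad(k\ge1).$$
They have uniform margins, are independent of $\theta$, and are independent of $k$ for large $k$. Put $U_0=D(0,5)$. Any sequence of maps $f_k$ with $N\to\infty$ has a subsequence converging to one of $g_0,g_1,\dots,g_\infty$. We call this a *limit map*.

**(R5) Postcritical sets** (Cheraghi [Ch1, §1.2], [Ch2]). The orbit of $v$ under $f_k$ is infinite, and stays in $\varphi_k(V)$ if $k\ge1$. Its closure $\mathcal P_k$ is connected, and contains or surrounds $0$.

Let $H_k$ be the union of $\mathcal P_k$ and its bounded complementary components. It is a continuum containing $0$ and $v$. It is forward invariant by the maximum principle. Following the critical orbit with (R3) gives
$$z\in\mathcal P_k\iff\Pi_kz\in\mathcal P_{k+1}\qquad(z\in\operatorname{int}G_k).\tag{1}$$

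## 4. Dynamics near the fixed point

In this section we omit the index $k$. We recall the standard construction of $\Phi$; see [Sh2, Ch1].

Near $0$ write $f(z)=z+z(z-\sigma)h(z)$, where $|h|\asymp1$ and $\sigma=(1-e^{2\pi i\alpha})/h(0)$. The covering
$$\tau(w)=\frac{\sigma}{1-e^{-2\pi i\alpha w}}$$
satisfies $|\tau(w)|\le C\big(\alpha+1/\operatorname{dist}(w,\mathbb Z/\alpha)\big)$. It lifts $f$ to
$$F(w)=w+\frac1{2\pi i\alpha}\log\Big(1-\frac{\sigma h(z)}{1+zh(z)}\Big)=w+1+O(z),\qquad z=\tau(w).\tag{2}$$

For a constant $R_0$, let
$$W=\{R_0-|\operatorname{Im}w|<\operatorname{Re}w<1/\alpha-R_0+|\operatorname{Im}w|\}.$$
There is a univalent map $L$ on $W$ with $L\circ F=L+1$, and $\Phi^{-1}=\tau\circ L^{-1}$ on $\Phi(G)$. Put $\hat L(w)=L(w+1/\alpha)-1/\alpha$. For $R_0$ large, Koebe's theorem and (R2) give
$$|L'-1|\le\tfrac1{100},\qquad |L(w)-w|\le C+|w|/50,\tag{3}$$
and the same bounds for $\hat L$.

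It follows that for $z\in G$, with constants independent of $R$,
$$|z|\le C\Big(\alpha+\frac1{\operatorname{dist}(\Phi(z),\{0,1/\alpha\})}\Big),\qquad|\Phi'(z)|\asymp\frac1{|z||z-\sigma|}.\tag{4}$$
In particular $G\subset D(0,C/R)$. Also,
$$z\in G,\ |z|\le\alpha^3\quad\Longrightarrow\quad|\Pi z|\le|z|/2.\tag{5}$$
Indeed, in this case $e^{2\pi\alpha\operatorname{Im}w}=|z-\sigma|/|z|\ge|z|^{-1/2}$, and $\operatorname{Im}L(w)\ge\frac12\operatorname{Im}w$.

For $k\ge1$, a point near $0$ has only one preimage in $U_k$. So an orbit can enter $G_k$ only through its *left edge*, meaning at a point with $\operatorname{Re}\Phi_k<R+1$. For $k=0$ it can also enter from $D(z_*,C/R)$.

Both $L$ and $\hat L$ are defined on the two cones $\pm\operatorname{Im}w>R_0+|\operatorname{Re}w|$. The resulting maps $E_\pm=L\circ\hat L^{-1}$ commute with $\xi\mapsto\xi+1$ and have bounded derivative. They therefore extend to half-planes $\pm\operatorname{Im}\xi>C$, where
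$$E_\pm(\xi)=\xi+t_\pm+O(e^{-2\pi|\operatorname{Im}\xi|}),\qquad E_\pm'(\xi)=1+O(e^{-2\pi|\operatorname{Im}\xi|}).\tag{6}$$

**Lemma 1.** We have $t_+=0$, $|t_-|\le C$ and $\operatorname{Im}t_-\ge c$.

*Proof.* Write $f'(\sigma)=e^{2\pi i\beta}$ with $\beta$ small. At the upper and lower ends, $F(w)-w$ tends to $1$ and $-\beta/\alpha$ respectively. So $L'$ tends to $1$ and $-\alpha/\beta$. This gives $t_+=0$ and $t_-=1/\alpha+1/\beta$.

Suppose $f$ tends to a limit map $g(z)=z+b_2z^2+b_3z^3+\cdots$. By the holomorphic index formula, $t_-\to2\pi i\gamma$, where $\gamma=1-b_3/b_2^2$. For $g_0$ we have $\gamma=1$.

For $g=S\circ\psi^{-1}$, put $j(z)=-4/z$. Then
$$jS\Psi(x)=\frac{(x+1)^6}{x(x-1)^4}=x+10+\frac{49}x+\cdots.$$
The map $j\psi\Psi(x)=x+c_0+c_1/x+\cdots$ is univalent and nonzero on $|x|>3/2$. By the area theorem and Bieberbach's inequality, $|c_1|\le9/4$ and $|c_0|\le3$. Since
$$jgj^{-1}(x)=x+(10-c_0)+\frac{49-c_1}{x}+\cdots,$$
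we get $\gamma=(49-c_1)/(10-c_0)^2$. Thus $|\gamma|\asymp1$ and $|\arg\gamma|<1$. ∎

Define the *turn map* on $\{\operatorname{Im}\xi\le-Y\}\subset\mathbb C/\mathbb Z$ by
$$\Lambda_k(\xi)=E_-(\xi-\alpha_{k+1}).$$
Recall that $1/\alpha_k\equiv\alpha_{k+1}\pmod 1$. So a gate point with coordinate $\xi$ in this region leaves the gate, stays near $0$, and returns with coordinate $\Lambda_k(\xi)$ modulo 1.

Choose $Y\gg R$ so that $\Lambda_k$ raises imaginary parts by an amount between $c$ and $C$, and $\operatorname{Exp}\Lambda_k(\xi)\notin U_{k+1}$. By (6), all defined iterates of $\Lambda_k$ have derivative of modulus $\asymp1$. Put $M=|v|e^{2\pi(Y+1)}$. We may assume that every $U_k$ lies in $D(0,M)$.

**Lemma 2.** There is $r>0$ such that every $z\in D(0,r)\setminus\{0,\sigma\}$ meets $G$ within a bounded number of iterates.

*Proof.* Take a lift $w$ with $0\le\operatorname{Re}w<1/\alpha$. It is far from $\mathbb Z/\alpha$ if $r$ is small. If $|\operatorname{Im}w|\le10R$, then $z\in G$ by (3).

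Otherwise let $w_1$ be the point at the same height with $\operatorname{Re}L(w_1)=1/\alpha-R$. By (3) and (6), $\operatorname{Re}L(w_1-1/\alpha)=-R+O(1)$. Some lift of $z$ lies between $w_1-1/\alpha$ and $w_1$. So $2R+O(1)$ iterates suffice. ∎

## 5. Accelerated orbits

### Exposed points

For $k\ge1$, a *target* is a point $b\in\partial U_k^-$ with $f_k(b)\in\mathcal P_k$. For $k=0$, the target is the nonzero preimage of $0$.

Targets exist for $k\ge1$. The full continuum $H_k$ contains both critical values of $S$. So $S^{-1}(H_k)$ is connected and contains $0$ and $-1$. It therefore meets $\varphi_k^{-1}(\partial U_k^-)$, which means that $f_k(\partial U_k^-)$ meets $H_k$. This curve is not contained in $H_k$, since then $f_k(U_k^-)\Subset U_k^-$ and $0$ would be attracting. So it meets $\partial H_k\subset\mathcal P_k$.

Call $z$ *exposed at level $k$* if it is joined to a target by a path of length at most $T$ whose $1/T$-neighborhood misses $\mathcal P_k\cup\{0\}$.

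**Lemma 3.** There is $T$ such that, for large $N$, the point $z$ is exposed at level $k$ in each of these cases:

1. $k\ge1$, $z\notin U_k^-$ and $|z|\le M$;
2. $k=0$ and $z\in D(z_*,C/R)$;
3. the points $z,f_kz,\dots,f_k^Tz$ all lie in $U_k\setminus(G_k\cup\{0,\sigma_k\})$.

*Proof.* In case 1, use a path outside the polygon $U_k^-$. In case 2, use a segment, since $\mathcal P_0$ misses a fixed disk about $z_*$.

Suppose case 3 fails along a sequence with $T,N\to\infty$. Pass to a subsequence on which $f_k\to g$, the points tend to $z$, chosen targets tend to $b$, and $\mathcal P_k\to\mathcal P$ in the Hausdorff metric. The set $\mathcal P$ is forward invariant, and it contains $0$ by (4). Let $H$ be $\mathcal P$ with its bounded complementary components filled in.

We claim that every $g$-orbit in $H$ tends to $0$. Approximate $x\in\mathcal P\setminus\{0\}$ by points of the critical orbits. By (4), those approximants that lie in the gate have $\Phi_k$ at bounded distance from $0$ or $1/\alpha_k$. So by (R3), after boundedly many steps all the approximants lie in the gate with $\operatorname{Re}\Phi_k$ bounded. Now (4) gives $g^t(x)=O(1/t)$.

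The orbit of $x$ never hits $0$, because $g$ has no other zero in $\mathcal P$. So $x$ lies in the open parabolic basin. On a bounded component of $\mathbb C\setminus\mathcal P$, the iterates are bounded and tend to $0$ near some boundary point. Vitali's theorem proves the claim.

By Lemma 2 the $g$-orbit of $z$ avoids $D(0,r)$, so $z\notin H$. Also $b\notin H$. For $k\ge1$ this holds because $H\Subset U_k^-$. For $k=0$ it holds because $z_*$ lies in the Julia set of $g_0$ and not in $\mathcal P$.

Join $z$ to $b$ by a polygonal path in $\mathbb C\setminus H$. Small modifications of this path expose all late terms of the sequence, a contradiction. ∎

### Moves

Fix an integer $A$ larger than $R+T^2+10$ and larger than the bound on the oscillation of $\arg z$ in (R2).

A *state* is a pair $(k,z)$, with $z\ne0$ if $k\ge1$. There are three kinds of move.

- **Step:** $(k,z)\to(k,f_kz)$. This is allowed if $z\in U_k$, unless $z\in G_k$ and $R+1\le\operatorname{Re}\Phi_k(z)\le1/\alpha_k-5A$.
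- **Descent:** $(k,z)\to(k+1,\Pi_kz)$. This is allowed if $z\in G_k$ and $\operatorname{Re}\Phi_k(z)\le1/\alpha_k-4A$.
- **Ascent:** This is allowed if $k\ge1$ and $z\notin U_k^-$. Write $z=\operatorname{Exp}\xi$. Apply $\Lambda_{k-1}$ zero or more times, ending at a point $\xi'$ with $\operatorname{Im}\xi'\ge-Y-1$. Move to $(k-1,x)$, where $x\in G_{k-1}$ satisfies $\Phi_{k-1}(x)\equiv\xi'\pmod 1$ and $\operatorname{Re}\Phi_{k-1}(x)-1/\alpha_{k-1}\in[-3A,-2A]$.

We may **stop** if $k=0$ and $|z|>4$. A *run* starts at $(0,z_0)$ with $|z_0|\le4$ and makes allowed moves until it stops, or forever. Some action is always allowed. The conditions overlap so that approximate tests suffice to choose one. An ascent must be followed by a step.

### Shadows

For $k\ge1$, choose a right inverse $\iota_k:\mathbb C^*\to G_{k-1}$ of $\Pi_{k-1}$ such that
$$\operatorname{Re}\Phi_{k-1}(\iota_kz)-1/\alpha_{k-1}\in[-4A,-3A].$$
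By (R2) we can make it continuous on $G_k$. Put $\chi_0=\mathrm{id}$ and $\chi_k=\iota_1\circ\cdots\circ\iota_k$. On $G_k$, the map $\chi_k$ is injective and either holomorphic or antiholomorphic. We call $\chi_kz$ the *shadow* of the state $(k,z)$.

By (1), a point $z\neq0$ lies in $\mathcal P_k$ if and only if its shadow lies in $\mathcal P_0$.

**Lemma 4.** There are integers $m_k$, with $m_0=1$ and $m_{k+1}\ge Nm_k/2$, such that for each $z\in U_k\setminus\{0\}$,
$$\chi_k(f_kz)=f_0^t(\chi_kz)\quad\text{for some }t\in[m_k/2,2m_k].$$
Every move sends the shadow to a point of its forward $f_0$-orbit.

*Proof.* We prove by induction the additional claim that $t=m_k$ works for iterates within the gate. The case $k=0$ is trivial.

Let $z\in U_{k+1}\setminus\{0\}$. By (R3), the $f_k$-orbit from $\iota_{k+1}z$ to $\iota_{k+1}f_{k+1}z$ consists of $1/\alpha_k+O(A)$ iterates within the gate and at most $\ell+1$ others. So we may take $t=(1/\alpha_k+O(A+\ell))m_k$. For large $N$, any two such values differ by a factor of at most 2.

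One value of $t$ occurs at uncountably many $z\in G_{k+1}$ with $\operatorname{Re}\Phi_{k+1}(z)\le1/\alpha_{k+1}-R-1$. By the identity theorem it works at all such $z$. Call it $m_{k+1}$.

The last assertion follows from the order of the three zones in the gate: first the descent zone, then the range of $\iota$, then the landing zone of ascents. ∎

Let $K_0$ be the filled Julia set of $f_0$, and put $K_k=\{0\}\cup\chi_k^{-1}(K_0)$. If an $f_k$-orbit stays in $U_k$, its shadows stay bounded. By Lemma 4 such an orbit lies in $K_k$. So $K_k$ contains $H_k$, the fixed point $\sigma_k$ and the critical point.

Write the hyperbolic metric of $\mathbb C\setminus K_0$ as $|dz|/d_0(z)$. It is invariant under $f_0$. Since $K_0$ is a continuum of diameter $\asymp1$, Koebe's theorem gives $d_0\asymp\operatorname{dist}(\cdot,K_0)$ on bounded sets.

Define $d_{k+1}(\Pi_kz)=|\Pi_k'(z)|\,d_k(z)$. By induction and (R3), this is well defined outside $K_{k+1}$, and every move preserves the metrics $|dz|/d_k$.

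**Lemma 5.** On $U_k\setminus K_k$ we have $d_k(z)\le C\operatorname{dist}(z,K_k)$. For $k\ge1$ we also have $d_k(z)\le C|z|$ on all of $\mathbb C\setminus K_k$.

*Proof.* We may assume $k\ge1$. First let $|z|\le M$. Since $H_k$ joins $0$ to $v$, the distance $\delta$ from $z$ to $K_k\setminus\{0\}$ in the metric $|dz|/|z|$ is bounded. Apply Koebe's distortion theorem to $\chi_{k-1}\circ\Phi_{k-1}^{-1}$ near $\Phi_{k-1}(\iota_kz)$. It gives $d_k(z)/|z|\le C\delta$, which implies both bounds.

The case $|z|>M$ reduces to this one by an iterate of $\Lambda_{k-1}$, whose derivative has modulus $\asymp1$. ∎

## 6. Runs are short

**Proposition 6.** Suppose $\operatorname{dist}(z_0,K_0)\ge2^{-n}$. Then every run from $z_0$ stops after $O(n^4)$ moves and uses only levels $k=O(n^2)$. At every state from which it makes a step or a descent, $d_k(z)\ge2^{-Cn}$.

Fix such a run. By Lemma 4, each of its states $(k,z)$ has $z\notin K_k$. We use two kinds of expansion.

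### Expansion outside the postcritical set

Let $\rho$ be the hyperbolic density of $X=\mathbb C\setminus H_0$, and put $u=\rho\,d_0$ on $\mathbb C\setminus K_0$. By the Schwarz lemma,
$$u\le1,\qquad u\circ f_0\ge u,\qquad u(z_0)\ge c2^{-n}.\tag{7}$$
The last bound uses $X\subset\mathbb C\setminus\{0,v\}$.

An *anchor* is a state of the run from which a step is made, and which is either exposed or the result of an ascent.

**Lemma 7.** There is an integer $C_1$ such that every anchor $(k,z)$ satisfies
$$d_k(z)\ge c2^{-n},\qquad u\big(f_0^{C_1m_k}(\chi_kz)\big)\ge(1+c)\,u(\chi_kz).$$

*Proof.* We will find $y\in X$ at bounded $\rho$-distance from $\chi_kz$ with $f_0^m(y)\in H_0$, where $m=C_1m_k$. This implies the second inequality. Indeed, $f_0^m:f_0^{-m}X\to X$ is a covering and $f_0^{-m}X\subset X\setminus\{y\}$. Removing a point at bounded distance increases the hyperbolic density by a definite factor.

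If $k=0$ and $z$ is exposed, take $y$ to be the target. In this case $\rho(z)\le2T$, so the first inequality follows from (7).

If $k\ge1$ and $z$ is exposed, put $j=k-1$ and $x=\iota_kz$. If $z$ results from an ascent, put $j=k$ and $x=z$. In both cases $\Pi_jx$ is exposed at level $j+1$; in the second case this is Lemma 3(1).

Lift the exposing path by $\Pi_j$, starting at $x$. The argument varies by at most $T^2$ along the path. So the lift stays inside $G_j$, as do the lifts of the $1/T$-disks along it.

By (1), $\chi_j$ maps these lifted disks into $\mathbb C\setminus\mathcal P_0$. Their images are connected to an escaping point, so they lie in $X$. By the Schwarz lemma, the image path has $\rho$-length at most $2T^2$, and
$$d_{j+1}(\Pi_jx)\ge u(\chi_jx)/(2T)\ge c2^{-n}.$$
After an ascent, $\Phi_j(x)-1/\alpha_j$ is bounded, so $|\Pi_j'(x)|\le C$. This proves the first inequality in both cases.

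Let $b'$ be the endpoint of the lift. By (R3) and (1), it reaches $\mathcal P_j$ within $5A+\ell+2$ iterates of $f_j$. By Lemma 4 we may take $y=\chi_jb'$. ∎

**Lemma 8.** Among any $T_1=5A+T+10$ consecutive steps, one starts at an exposed state.

*Proof.* Suppose not. If the orbit is in the gate, it leaves within $5A+2$ steps, since otherwise a step would be forbidden. By Lemma 3(3) it enters the gate within $T+1$ further steps. By Lemma 3(2) it enters through the left edge. Then one of the next two steps is forbidden. ∎

### Expansion along descents

A *block* consists of at most $T_1$ steps followed by a descent. Let $\omega$ be the hyperbolic density of the orbifold $\mathcal O$ given by $\mathbb C^*$ with a cone point of order 2 at $v$. Put $\mu(z)=\max(\omega(z),\kappa/|z|)$.

**Lemma 9.** For small $\kappa$ and large $N$, every block starting at a level $k\ge1$ expands $\mu(z)|dz|$ by a factor of at least $1+c$.

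*Proof.* Choose $r_0$ so small that, for starting points in $D(0,r_0)$, the steps of a block change $|z|$ and the metric $|dz|/|z|$ by factors of at most 2. By (4), and because $R$ is large, such a block expands $|dz|/|z|$ by at least
$$\max\big(2,\ c/(|z|+\alpha_k)\big).\tag{8}$$

Choose $\kappa$ so that $\omega>\kappa/|z|$ on $r_0\le|z|\le M$. If $\mu(z)=\kappa/|z|$ at the starting point, then (8) proves the lemma. Otherwise $|z|\ge r_1$ for a constant $r_1>0$, and it suffices to show that the block expands $\omega$.

Suppose this fails along a sequence with $N\to\infty$ and expansion factors at most $1+o(1)$. We may assume that the number of steps is constant, $f_k\to g$, and the starting points tend to $z_\infty\ne0$. By (4), we may also assume that $\Phi_k$ at the point of descent stays at bounded distance from either $1/\alpha_k$ or $0$.

*First case: near $1/\alpha_k$.* Orbits enter the gate only through the left edge, so the whole block lies in the gate and acts as $\Pi_k$. The cusp asymptotics of $\omega$ give
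$$\operatorname{Exp}^*\omega\ge \frac{c}{1+|\operatorname{Im}\xi|},\qquad\omega(z)\le \frac C{|z|\log(1/|z|)}.$$
Since $\alpha_k\to0$, (4) gives $|\operatorname{Im}\Phi_k(z)|\le C/|z|$ and $|\Phi_k'(z)|\ge c/|z|^2$. So the expansion is at least $c\log(1/|z|)$, with $c$ independent of $R$. This exceeds 2 for large $R$, a contradiction.

*Second case: near $0$.* The block maps converge near $z_\infty$ to $\Theta=\operatorname{Exp}\circ\,\Phi_{\rm att}$. Here $\Phi_{\rm att}$ is the attracting Fatou coordinate of $g$, extended to the parabolic basin $\mathcal B$.

Suppose $g=g_j$ with $j<\infty$, and use its extension from (R4). Any disk in $\mathbb C$ has an integer translate in the image of the attracting petal. Pulling back by iterates of $g$ shows that $\Theta:\mathcal B\to\mathbb C^*$ is an antiholomorphic branched covering. It is branched only over $v$. Its local degrees are at most 2, since $v$ is not periodic.

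Give $\mathcal B$ a cone point of order 2 at each noncritical preimage of $v$. Then $\Theta$ is a local isometry from this orbifold to $\mathcal O$. The cone points include both $v$ and $g(v)$. So the metric of $\mathcal B$ dominates the hyperbolic metric of $\mathbb C^*$ with these two cone points. By the Schwarz lemma, the latter is at least $(1+c)\omega$ on $r_1/2\le|z|\le M$.

Thus $\Theta$ expands $\omega$ by at least $1+c$ there. The constant is independent of $j$, because $g_j(v)$ stays in a compact subset of $\mathbb C^*\setminus\{v\}$. By continuity the same bound holds for $g_\infty$.

It remains to transfer the bound to the block maps. This is immediate unless $\Theta(z_\infty)=v$. In that situation there are three possibilities.

- If $z_\infty=v$, the block maps also fix $v$. Their expansion factors converge, as one sees in the coordinate $\sqrt{z-v}$.
- If $z_\infty$ is critical, the block maps have a nearby critical point mapping exactly to $v$. The factors again converge.
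- Otherwise the factors tend to infinity.

Each possibility contradicts the choice of the sequence. ∎

### Proof of Proposition 6

Cut the run into *stretches*, each starting at the initial state or at an anchor and ending at the next anchor, if there is one. By Lemma 8, a stretch consists of blocks, possibly followed by at most $T_1$ steps and one ascent.

*Each stretch has $O(n)$ moves.* At its start, $d_k\ge c2^{-n}$. The critical point lies in $K_k$, so Lemma 5 gives $|f_k'(z)|\ge c\,d_k(z)$. Hence every step satisfies
$$d_k(f_kz)\ge c\,d_k(z)^2.\tag{9}$$
By (9) and (4), the quantity $\nu=\mu\,d_k$ is at least $2^{-Cn}$ after the first block. Each further block multiplies $\nu$ by at least $1+c$. On $U_k$ we have $\mu\le C\max(|z|^{-1},|z-v|^{-1/2})$, so Lemma 5 gives
$$\nu\le C\max\big(d_k/|z|,\ \sqrt{d_k}\big)\le C.\tag{10}$$
Thus there are $O(n)$ blocks.

*The lower bound on $d_k$.* We claim that each state produced by a descent has $|z|\ge2^{-C'n}$, for a large constant $C'$.

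Otherwise no ascent or exposed state can occur during the next $T_1$ steps. So the next moves form a block of the same stretch. Combine (8), the lower bound on $\nu$, and the bound on $d_{k+1}$ from Lemma 5. They give $|z|+\alpha_k\ge2^{-Cn}$, with $C$ independent of $C'$.

For large $C'$ this forces $2|z|\le\alpha_k^3$. By (5), the next descent produces a point of modulus at most $|z|$. Repeating the argument gives infinitely many blocks in one stretch, which is impossible.

The claim and (10) give $d_k\ge2^{-Cn}$ after each descent that lands in $U_k$. By (9), a bound of the same form holds during the following steps.

*Each level has $O(n)$ anchors.* If an anchor at level $k$ has shadow $f_0^t(z_0)$, assign it the time interval $[t,t+C_1m_k]$. By Lemma 7, $\log u$ grows by at least $c$ over this interval. By Lemma 4, the starting times of anchors at level $k$ are at least $m_k/2$ apart. So their intervals have bounded overlap. By (7), the total growth of $\log u$ is $O(n)$.

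*The levels are $O(n^2)$.* Call an anchor a *record* if its level exceeds that of all earlier anchors. For large $N$ we have $m_{k+1}/2\ge C_1m_k$. So the interval of one record ends by the time the step at the next record is completed. The intervals of records thus have bounded overlap, and there are $O(n)$ records. One stretch raises the level by $O(n)$, so all levels are $O(n^2)$.

Altogether there are $O(n^3)$ anchors and $O(n^4)$ moves. ∎

## 7. Computing a run

The algorithm follows a run numerically. Fix $s=Cn$ with $C$ large. The algorithm *aborts* if the bounds on levels or moves in Proposition 6 are exceeded. It also aborts if, when about to make a step or descent, it finds $|z|$, $|z-\sigma_k|$ or $|f_k'(z)|$ smaller than $2^{-s}$. This test need only be accurate to a factor of 2.

By Proposition 6 and Lemma 5, the algorithm does not abort when $\operatorname{dist}(z_0,K_0)\ge2^{-n}$.

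Call a subroutine *stable* if, from data with absolute error $2^{-p}$, it produces results with error $2^{-p+\operatorname{poly}(n,\log p)}$ in time $\operatorname{poly}(n,p)$. We will compose $\operatorname{poly}(n)$ stable subroutines from a fixed list. So a working precision $p=n^{C}$ suffices. We may assume $n$ is large.

We use two standard facts about bounded holomorphic functions.

- If the function is defined on a disk $4D$, interpolation at $O(p)$ equally spaced points of $\partial(2D)$ stably recovers it and its derivative on $D$.
- If it is defined on a neighborhood of a segment, of relative width at least $1/\operatorname{poly}(p)$, interpolation at $\operatorname{poly}(p)$ Chebyshev nodes stably recovers it on the segment. The same holds for its integral.

Cover $\overline{U_k}$ by finitely many fixed disks $D$ with $4D\subset U_k^+$ and $0\notin\partial(2D)$. A *table* for $f_k$ lists its values at the interpolation points. For $f_0$ we use its formula. The digit oracle gives each $\alpha_k$ to $p$ bits in time $\operatorname{poly}(k,p)$.

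We now assume a table for $f=f_k$. The number $\alpha=\alpha_k$ may be far smaller than $2^{-p}$, so we must avoid dividing by it.

### The covering coordinate

Cauchy integrals on a fixed circle give $\sigma$ and $h$ stably. The ratio $\sigma/\alpha$ is analytic in $\alpha$ and $h(0)$, including at $\alpha=0$. The singularity of (2) at $\alpha=0$ is likewise removable.

Hence $\tau(w)$ and $F(w)$ are stably computable when $|w|\le2^{O(n)}$ and $w$ is far from $\mathbb Z/\alpha$. If $|\alpha w|\le1/2$, use the analytic function $x/(1-e^{-2\pi ix})$. Otherwise $\alpha\ge2^{-O(n)}$, and the direct formula is stable.

Similarly, suppose $|z|,|z-\sigma|\ge2^{-s}$. The principal lift
$$w(z)=-\frac{\log(1-\sigma/z)}{2\pi i\alpha}$$
is stably computable and has modulus $2^{O(n)}$. Use $\log(1-x)/x$ if $|\sigma/z|\le1/2$. Otherwise $\alpha\ge c2^{-s}$.

### The Fatou coordinate

Put $R_1=R_0+30$ and
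$$W^\flat=\{R_1-|\operatorname{Im}w|/3\le\operatorname{Re}w\le1/\alpha-R_1+|\operatorname{Im}w|/3\}.$$
The 20-neighborhood of $W^\flat$ lies in $W$. By (3), $L^{-1}(\Phi(G))$ lies well inside $W^\flat$ when $R$ is large.

**Lemma 10.** The derivative $L'(w_0)$ is stably computable for $w_0\in W^\flat$ with $|w_0|\le2^{O(n)}$. The same holds for $\hat L'$ on $W^\flat-1/\alpha$.

*Proof.* We treat $L$; the proof for $\hat L$ is identical. Take a line through $w_0$ and a real point of $W^\flat$, with $|dx/dy|\le1/3$. The whole line lies in $W^\flat$. Let $I$ be its segment of length $4p$ centered at $w_0$. Let $I_0$ be the middle half of $I$, translated by $-1/2$.

The ellipse with foci at the ends of $I$ and minor semiaxis 16 lies in $W$. Its Bernstein parameter $\varrho$ satisfies $\log\varrho\asymp1/p$. So the Chebyshev coefficients of $L-L(w_0)$ on $I$ are at most $Cp\varrho^{-j}$. Truncation at degree $O(p^2)$ has error at most $2^{-2p}$ on the smaller ellipse with parameter $\varrho^{1/2}$. This smaller ellipse contains the 4-neighborhood of $I_0$.

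We seek a polynomial $q$ of that degree satisfying two conditions:

- The real and imaginary parts of its $j$-th Chebyshev coefficient have modulus at most $2Cp\varrho^{-j}$.
- At $O(p^2)$ Chebyshev nodes $x$ of $I_0$, the real and imaginary parts of $q(F(x))-q(x)-1$ have modulus at most $\varepsilon$.

Here we use the computed values of $F$ and rational approximations of all other data. For a suitable $\varepsilon=2^{-p+\operatorname{poly}(n,\log p)}$, the truncated series satisfies both conditions with room to spare. This is a linear program of polynomial size, so a solution can be found in polynomial time [Kh].

Every solution is $O(p^2)$ on the smaller ellipse. Thus $e=q\circ F-q-1$ is $O(p^2)$ on the 1-neighborhood of $I_0$. Interpolation gives $|e|\le\operatorname{poly}(p)\,\varepsilon$ on all of $I_0$.

Put $\xi_0=L(w_0)$ and $\eta(\xi)=q(L^{-1}\xi)-(\xi-\xi_0)$. On $L(I_0)$ we have $\eta(\xi+1)-\eta(\xi)=e(L^{-1}\xi)$. By (3), the curve $L(I_0)$ is a graph over the imaginary axis, and $\xi_0$ lies between it and its translate by 1. Both curves stay at distance at least $1/4$ from $\xi_0+\mathbb Z$.

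Join the ends of the two curves by horizontal segments. The residue theorem gives
$$\eta'(\xi_0)=\frac1{2\pi i}\oint\frac{\pi^2\,\eta(\xi)}{\sin^2\pi(\xi-\xi_0)}\,d\xi.$$
The two long sides cancel up to $\operatorname{poly}(p)\,\varepsilon$. The horizontal sides contribute $O(p^2e^{-\pi p})$. Since $\eta'(\xi_0)=q'(w_0)/L'(w_0)-1$, the number $q'(w_0)$ is the required approximation. ∎

To compute $L$, integrate $L'$ from $R_1$, first along the real axis and then along a line as above. The path splits into $O(n)$ segments, each with a neighborhood of definite relative width in $W$. The same method applies to $\hat L$, starting from $-R_1$. The additive constants are fixed by
$$L\big(w(f^Rv)\big)=R+1,\qquad \hat L(ip)=L(ip)+O(2^{-p}).$$
The second relation follows from (6) and $t_+=0$. Thus we find the coordinate at the exit of the gate without crossing the gate.

We also need $\hat L^{-1}(\xi)$ when $-3A\le\operatorname{Re}\xi\le-R$ and $|\xi|\le2^{O(n)}$. By (3), the map $w\mapsto w-\hat L(w)+\xi$ is a contraction of $D(\xi,|\xi|/10)$ into itself. So $O(p)$ iterations compute the inverse stably.

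### The next table

Let $\zeta=\operatorname{Exp}\xi$ be an interpolation point for $f_{k+1}$. Choose $\xi'\equiv\xi-\alpha_{k+1}\pmod 1$ with real part in $[-R-2,-R]$, and put $x=\tau(\hat L^{-1}\xi')$. Then $x\in G_k$ and $\Pi_kx=\zeta$. By (R3),
$$f_{k+1}(\zeta)=\operatorname{Exp}L\big(w(f_k^{\ell+4}x)\big).$$
All iterates here lie in $U_k$, and the final lift is bounded. So the table for $f_{k+1}$ is stably computable from the table for $f_k$ and the numbers $\alpha_k,\alpha_{k+1}$. We compute the $O(n^2)$ tables in order.

### The moves

At levels $k\ge1$ we store $z$ as $\xi\in\mathbb C/\mathbb Z$, where $z=\operatorname{Exp}\xi$. Then $|\operatorname{Im}\xi|\le2^{O(n)}$ throughout. The margins in the definitions allow a stable decision on whether to ascend or stop. Steps are evaluated from the tables.

To choose between a step and a descent at a point $z$ near $0$, examine its lifts $w(z)+j/\alpha$ in $W^\flat$. There are $O(n)$ of them, because $\alpha|\operatorname{Im}w(z)|=O(n)$. If $1/\alpha$ is much larger than $|w(z)|$, only $j=0,1$ can occur, and we use $L(w(z))$ and $\hat L(w(z))$. Otherwise all these lifts have modulus $2^{O(n)}$, and we use $L$. This determines an allowed move, and the result of a descent.

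For an ascent we must iterate a turn map $\Lambda$, possibly $2^{O(n)}$ times. First compute
$$t_-=L(-ip)-\hat L(-ip)+O(2^{-p}).$$
By (6), while $\operatorname{Im}\xi<-p$, the map $\Lambda$ is a fixed translation up to errors whose sum is $O(2^{-p})$. We perform all those iterates with one multiplication. By Lemma 1, only $O(p)$ iterates remain, and we evaluate each as $L\circ\hat L^{-1}$. Their errors add, up to a constant factor, because iterates of $\Lambda$ have bounded derivative. Finally we compute the landing point with $\tau\circ\hat L^{-1}$.

The same formulas give the derivative of each move. In the stored coordinates, its modulus lies between $2^{-O(n)}$ and $2^{O(n)}$. So we can compute the product $\Delta$ of these moduli along the run to within a factor of 2.

### Proof of Theorem A

Suppose the run stops at $(0,z)$. Then $z_0\notin K_0$ by Lemma 4. Also $4<|z|<50$, so $d_0(z)\asymp1$. Since the moves preserve the metrics $|dz|/d_k$,
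$$\operatorname{dist}(z_0,K_0)\asymp d_0(z_0)=d_0(z)/\Delta\asymp1/\Delta.$$
If the algorithm aborts, then $\operatorname{dist}(z_0,K_0)<2^{-n}$.

We therefore have a polynomial-time test that answers "far" when the distance is at least $2^{-n}$, and "near" when it is at most $c2^{-n}$. Points with $|z_0|>4$ are far. The linear conjugacy transfers the test to $K_\theta$.

Given $z$ and $n$, apply the test at scale $n+O(1)$ to the $O(1)$ points of a sufficiently fine grid in $D(z,\frac32 2^{-n})$. Output 1 if some answer is "near", and 0 otherwise. This computes $K_\theta$, and all bounds are uniform over $\mathrm{HT}_N$. ∎

## References

- [BBY1] I. Binder, M. Braverman, M. Yampolsky, *On computational complexity of Siegel Julia sets*, Comm. Math. Phys. 264 (2006).
- [BBY2] I. Binder, M. Braverman, M. Yampolsky, *Filled Julia sets with empty interior are computable*, Found. Comput. Math. 7 (2007).
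- [Br1] M. Braverman, *Computational complexity of Euclidean sets: hyperbolic Julia sets are poly-time computable*, thesis, Toronto, 2004.
- [Br2] M. Braverman, *Parabolic Julia sets are polynomial time computable*, Nonlinearity 19 (2006).
- [BY1] M. Braverman, M. Yampolsky, *Constructing non-computable Julia sets*, arXiv:math/0604371.
- [BY2] M. Braverman, M. Yampolsky, *Computability of Julia sets*, Moscow Math. J. 8 (2008).
- [BC] X. Buff, A. Chéritat, *Quadratic Julia sets with positive area*, Ann. of Math. 176 (2012).
- [Ch1] D. Cheraghi, *Typical orbits of quadratic polynomials with a neutral fixed point: non-Brjuno type*, arXiv:1001.4030.
- [Ch2] D. Cheraghi, *Topology of irrationally indifferent attractors*, arXiv:1706.02678.
- [CC] D. Cheraghi, A. Chéritat, *A proof of the Marmi–Moussa–Yoccoz conjecture for rotation numbers of high type*, Invent. Math. 202 (2015).
- [Du] A. Dudko, *Computability of the Julia set. Nonrecurrent critical orbits*, arXiv:1109.2946.
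- [DY1] A. Dudko, M. Yampolsky, *Poly-time computability of the Feigenbaum Julia set*, arXiv:1404.1236.
- [DY2] A. Dudko, M. Yampolsky, *Almost every real quadratic polynomial has a poly-time computable Julia set*, arXiv:1702.05768.
- [DY3] A. Dudko, M. Yampolsky, *On computational complexity of Cremer Julia sets*, arXiv:1907.11047.
- [IS] H. Inou, M. Shishikura, *The renormalization for parabolic fixed points and their perturbation*, preprint, Kyoto, 2006.
- [Kh] L. Khachiyan, *A polynomial algorithm in linear programming*, Dokl. Akad. Nauk SSSR 244 (1979).
- [Mc] C. McMullen, *Complex Dynamics and Renormalization*, Princeton, 1994.
- [Re] R. Rettinger, *A fast algorithm for Julia sets of hyperbolic rational functions*, Electron. Notes Theor. Comput. Sci. 120 (2005).
- [Sh1] M. Shishikura, *The Hausdorff dimension of the boundary of the Mandelbrot set and Julia sets*, Ann. of Math. 147 (1998).
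- [Sh2] M. Shishikura, *Bifurcation of parabolic fixed points*, in *The Mandelbrot Set, Theme and Variations*, Cambridge, 2000.
- [SY] M. Shishikura, F. Yang, *The high type quadratic Siegel disks are Jordan domains*, arXiv:1608.04106.
- [Y] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque 231 (1995).
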